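\documentclass[11pt]{amsart}

\usepackage{amssymb, amsthm, amsmath}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage[breaklinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conjecture}[thm]{Conjecture}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\vbl}{\operatorname{vbl}}

\title{Orthogonal chain decompositions of the Boolean lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two decompositions of $2^{[n]}$ into $\binom{n}{\lfloor n/2\rfloor}$ chains are orthogonal if no two sets lie on a common chain in both of them. Shearer and Kleitman conjectured in 1979 that there are $\lfloor n/2\rfloor+1$ pairwise orthogonal decompositions, which would be best possible. To our knowledge, the largest number constructed so far is four. We prove the conjecture for all sufficiently large $n$. The main tool is a conflict-free version of K\H onig's edge coloring theorem that uses no extra colors. It applies to regular bipartite graphs with many short cycles, however large their order is compared to their degree.
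\end{abstract}

\maketitle

\section{Introduction}

Throughout, $[n]=\{1,\dots,n\}$, and $2^{[n]}$ is the family of all subsets of $[n]$, ordered by inclusion. Its $\ell$-element members form \textit{layer $\ell$}. We write $X+a$ for $X\cup\{a\}$ and $X-a$ for $X\setminus\{a\}$.

\medskip

By the theorems of Sperner and Dilworth, the least number of chains into which $2^{[n]}$ can be partitioned is $\binom{n}{\lfloor n/2\rfloor}$. Shearer and Kleitman \cite{SK} asked how many such partitions can be chosen without using any comparable pair twice.

\begin{definition}
A \textit{chain decomposition} of $2^{[n]}$ is a partition of $2^{[n]}$ into $\binom{n}{\lfloor n/2\rfloor}$ chains. Two chain decompositions are \textit{orthogonal} if every chain of the first has at most one set in common with every chain of the second.
\end{definition}

The following upper bound is from \cite{SK}.

\begin{prop}\label{upper}
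There are at most $\lfloor n/2\rfloor+1$ pairwise orthogonal chain decompositions of $2^{[n]}$.
\end{prop}

\begin{proof}
Let $m=\lfloor n/2\rfloor$ and fix a set $X$ of size $m+1$. Every chain of a chain decomposition meets layer $m$. So in each decomposition, the chain of $X$ contains one of the $m+1$ subsets of $X$ of size $m$. By orthogonality, different decompositions use different subsets.
\end{proof}

\begin{conjecture}[Shearer and Kleitman \cite{SK}]\label{conj}
There are $\lfloor n/2\rfloor+1$ pairwise orthogonal chain decompositions of $2^{[n]}$.
\end{conjecture}

Shearer and Kleitman constructed two orthogonal decompositions for all $n\ge 2$. They deduced that two independent samples $X,Y$ from any distribution on $2^{[n]}$ satisfy $X\subseteq Y$ with probability at least $1/\binom{n}{\lfloor n/2\rfloor}$. Almost forty years later, Spink \cite{Sp} found three decompositions for all large $n$. D\"aubel, J\"ager, M\"utze, and Scheucher \cite{DJMS} then found four for $n\ge 60$. Both results come from taking products of symmetric chain decompositions of small cubes. We know of no earlier construction with more than four.

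\subsection{Our results}

We prove Conjecture \ref{conj} for all but finitely many $n$.

\begin{thm}\label{main}
There is an $n_0$ such that for every $n\ge n_0$, the lattice $2^{[n]}$ has $\lfloor n/2\rfloor+1$ pairwise orthogonal chain decompositions.
\end{thm}

Our proof has some features in common with the work of Li, Patk\'os, and Wang \cite{LPW} on maximal anti-Ramsey problems for posets. They express a rainbow condition in $2^{[n]}$ through an auxiliary graph of conflicts, and in their embeddings of tree blow-ups they treat short and long jumps separately. Short jumps can collide only if the coordinates involved lie in one small set, so collisions can be resolved at random. Long jumps leave so many options that collisions are easy to avoid.

In our proof, all decompositions are grown together, from the middle layer outward. Adding a layer means coloring the edges between two consecutive layers while avoiding a graph of conflicts, and the conflicts of a given chain are confined to a small set of coordinates. The few sets far from the middle are attached by long jumps.

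The main difficulty is that no loss can be afforded. As the proof of Proposition \ref{upper} shows, every edge between layers $\lfloor n/2\rfloor$ and $\lfloor n/2\rfloor+1$ has to be used. We therefore need an exact edge coloring theorem, which we prove for the following class of graphs.

\begin{definition}
A finite connected $\Delta$-regular bipartite multigraph is \textit{well-knit} if
\begin{itemize}
\item[(K1)] its cycle space over $\mathbb{F}_2$ is generated by cycles of length at most $8$, and
\item[(K2)] the two ends of every edge are joined by at least $\Delta/4$ edge-disjoint paths of length at most $8$.
\end{itemize}
\end{definition}

Let $G$ be a bipartite multigraph with parts $V_1,V_2$ and edge set $E$. A \textit{star} is the set of all edges at a vertex of $V_1$, so the stars partition $E$. A \textit{conflict graph} is a graph $\Gamma$ on $E\times[\Delta]$ in which $(e,\alpha)$ and $(e',\beta)$ can be adjacent only if $e,e'$ are distinct edges of the same star. For $T\subseteq E\times[\Delta]$ we put $T_e=\{\alpha:(e,\alpha)\in T\}$, and we say that $e$ \textit{occurs} in $T$ if $T_e\ne\emptyset$.

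\begin{thm}\label{konig}
The following holds for all sufficiently large $\Delta$. Let $G$ be a well-knit $\Delta$-regular bipartite multigraph, and let $\Gamma$ be a conflict graph of maximum degree at most $\Delta^{3/4}$. Let $\cT$ be a family of subsets of $E\times[\Delta]$, each of size at most $\Delta^6$, such that every edge occurs in at most $\Delta^6$ of them. Then $G$ has a proper edge coloring $c:E\to[\Delta]$ such that
\begin{enumerate}
\item $\{(e,c(e)):e\in E\}$ is an independent set of $\Gamma$, and
\item $|\{e:(e,c(e))\in T\}|\le \Delta^{1/25}(|T|/\Delta+1)$ for every $T\in\cT$.
\end{enumerate}
\end{thm}

We call the members of $\cT$ \textit{tests}. We will use them to keep the conflict graph of the next layer sparse.

Theorems that give almost perfect conflict-free matchings were proved by Delcourt and Postle \cite{DP} and by Glock, Joos, Kim, K\"uhn, and Lichev \cite{GJKKL}. To get an exact result, we repeatedly split $G$ at random into regular subgraphs. Jain and Pham \cite{JP} and Keevash \cite{Ke} used this strategy for edge colorings of complete bipartite graphs. Our graphs have exponentially many vertices and have sparse cuts, so we have to control all cuts at once. We do this with the local lemma, in the spirit of Bilu and Linial \cite{BL}.

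\section{Conflict-free edge colorings}

This section contains the proof of Theorem \ref{konig}. We first collect the tools and then carry out the splitting. We assume throughout that $\Delta$ is sufficiently large, and we write $\Lambda=\ln\Delta$.

\subsection{Cuts and the local lemma}

We use the local lemma in the following form.

\begin{lem}\label{lll}
Consider finitely many independent random variables and a finite family $\cB$ of events, where $B\in\cB$ is determined by a nonempty set $\vbl(B)$ of the variables. Let $0<a\le 1/2$, and suppose that every variable $v$ satisfies
\[
\sum_{B:\,v\in\vbl(B)}\PP(B)\exp(2a|\vbl(B)|)\le a .
\]
Then with positive probability no event of $\cB$ occurs. Moreover, if $\varphi\ge0$ is a function of the variables in a set $S$, then
\[
\EE[\varphi\mid \text{no event of $\cB$ occurs}]\le \exp(2a|S|)\,\EE\varphi .
\]
\end{lem}

\begin{proof}
Put $x_B=\PP(B)\exp(2a|\vbl(B)|)\le 1/2$. For a set $S$ of variables, let $\pi(S)$ be the product of $1-x_B$ over all $B$ with $\vbl(B)\cap S\neq\emptyset$. Since $1-x\ge\exp(-2x)$ on $[0,1/2]$, we have $\pi(S)\ge\exp(-2a|S|)$. Hence $\PP(B)\le x_B\,\pi(\vbl(B))$, and the asymmetric local lemma applies. Under this hypothesis, conditioning on avoiding $\cB$ multiplies the probability of any event determined by $S$ by at most $1/\pi(S)$, see \cite{HSS}. Applying this to the level sets of $\varphi$ gives the last statement.
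\end{proof}

For a vertex set $U$, the \textit{cut} $\delta(U)$ is the set of edges with exactly one end in $U$. It is a \textit{bond} if $U$ and its complement are both nonempty and induce connected subgraphs. In a connected graph, the bonds are exactly the minimal nonempty cuts.

The next bound does not depend on the number of vertices. Its proof combines Karger's use of tree packings to count cuts \cite{Ka} with Tim\'ar's argument for the connectedness of minimal cuts \cite{Ti}.

\begin{lem}\label{bonds}
There is an absolute constant $c_0$ with the following property. In a well-knit $\Delta$-regular graph, every bond has at least $\Delta/4$ edges, and every edge lies in at most $\Delta^{c_0r/\Delta}$ bonds of size $r$.
\end{lem}

\begin{proof}
We measure distances between edges in the line graph. If an edge $e$ belongs to a cut, then each path given by (K2) contains an edge of that cut. So the cut has at least $\Delta/4$ edges within distance $8$ of $e$. In particular, the edge connectivity is at least $\Delta/4$. By the theorem of Tutte and Nash-Williams (see \cite{Sch}), a $2j$-edge-connected multigraph has $j$ edge-disjoint spanning trees. Fix $\lfloor\Delta/8\rfloor$ such trees.

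Let $C$ be a bond of size $r$ containing a given edge $e_0$. One of the fixed trees meets $C$ in a set $S_1$ of at most $9r/\Delta$ edges. This tree and $S_1$ determine the two sides of $C$, and hence $C$ itself.

We claim that $C$ is connected under the relation of being at distance at most $8$. Otherwise $C$ has a partition into nonempty sets $C_1,C_2$ such that no cycle of length at most $8$ meets both. Every such cycle then meets $C_1$ in an even number of edges. By (K1) so does every cycle. Thus $C_1$ is a cut, contrary to the minimality of $C$.

Let $S_2\subseteq C$ be a maximal set that contains $e_0$ and whose edges are at pairwise distance more than $16$. The balls of radius $8$ around these edges are disjoint, so $|S_2|\le 4r/\Delta$. Every edge of $C$ is within distance $16$ of $S_2$. Therefore $S_1\cup S_2$ is a connected set of size at most $13r/\Delta$ in the graph that joins two edges when their distance is at most $40$. This graph has maximum degree at most $d=(2\Delta)^{41}$, so it has at most $(3d)^j$ connected sets of size $j$ containing $e_0$. Choosing the tree, the set $S_1\cup S_2$, and its subset $S_1$, we find that there are at most
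\[
\Delta\sum_{j\le 13r/\Delta}(6d)^j
\]
possibilities for $C$. As $r/\Delta\ge1/4$, the lemma follows.
\end{proof}

Regular subgraphs will come from the following consequence of Hoffman's circulation theorem.

\begin{lem}\label{flow}
Let $G$ be a connected bipartite multigraph with parts $V_1,V_2$, and let $H$ be a $d$-regular spanning subgraph. Let $F^-\subseteq F^+\subseteq H$, and let $p\in[0,1]$ be such that $pd$ is an integer. For a vertex set $U$ and $e\in\delta(U)\cap H$, put
\[
\xi_U(e)=\begin{cases}
\mathbf 1[e\in F^-]-p & \text{if the end of $e$ in $V_1$ lies in $U$,}\\
p-\mathbf 1[e\in F^+] & \text{otherwise.}
\end{cases}
\]
Suppose that $\sum_{e\in\delta(U)\cap H}\xi_U(e)\le0$ whenever $\delta(U)$ is a bond of $G$. Then there is a $pd$-regular spanning subgraph $F$ with $F^-\subseteq F\subseteq F^+$.
\end{lem}

\begin{proof}
We first extend the inequality to all $U$. The cut $\delta(U)$ is the disjoint union of the cuts $\delta(U')$, where $U'$ runs over the components of $G[U]$. In turn, $\delta(U')$ is the disjoint union of the bonds $\delta(V(G)\setminus W)$, where $W$ runs over the components of $G-U'$. In both decompositions each edge keeps the same end inside the defining set, so the inequalities add up.

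Orient $H$ from $V_1$ to $V_2$. We seek an integral flow between $l=\mathbf 1_{F^-}$ and $u=\mathbf 1_{F^+}$ whose net outflow $b(v)$ is $pd$ on $V_1$ and $-pd$ on $V_2$. These outflows sum to zero. By Hoffman's theorem (see \cite{Sch}), such a flow exists if $l(\delta^{\rm out}(U))-u(\delta^{\rm in}(U))\le b(U)$ for all $U$. The constant flow $p$ has the same net outflows, so $b(U)=p|\delta^{\rm out}(U)|-p|\delta^{\rm in}(U)|$. Thus Hoffman's condition is exactly our inequality.
\end{proof}

\subsection{Proof of Theorem \ref{konig}}

For $0\le i\le 97$, set
\[
s=\lfloor\Delta^{1/100}\rfloor,\qquad g_i=\Delta/s^i,\qquad K_i=\Lambda^{5i},\qquad \lambda=\Delta^{-1/4},\qquad \tau=\Delta^{-1/5}.
\]
Then $g_i\ge s^{100-i}$, $g_{97}=(1+o(1))\Delta^{3/100}$, and $\lambda/\tau\le s^{-5}$.

We fix a hierarchy of intervals of colors, called \textit{palettes}. The only palette of level $0$ is $[\Delta]$. Each palette of level $i<97$ is divided as evenly as possible into $s$ intervals, its \textit{children}, which are the palettes of level $i+1$. A palette of level $i$ has size $\lfloor g_i\rfloor$ or $\lceil g_i\rceil$, and there are fewer than $\Delta$ palettes in all.

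For sets $I,J$ of colors, let $\gamma_{ee'}(I,J)$ be the number of edges of $\Gamma$ between $\{e\}\times I$ and $\{e'\}\times J$. This is zero unless $e,e'$ are distinct edges of one star.

Suppose that every edge $e$ is assigned a palette $Q(e)$ of level $i$, and write $H_Q=\{e:Q(e)=Q\}$. We call the assignment \textit{$i$-good} if it has the following four properties.

\begin{itemize}
\item[(P1)] For every palette $Q$ of level $i$, the spanning subgraph $H_Q$ is $|Q|$-regular, and $|C\cap H_Q|\ge 10^{-i}g_i|C|/\Delta$ for every bond $C$ of $G$.
\item[(P2)] For every test $T$, we have $g_i^{-1}\sum_e|T_e\cap Q(e)|\le K_i(|T|/\Delta+1)$.
\item[(P3)] For every edge $e$, its \textit{load} $f(e)=g_i^{-2}\sum_{e'}\gamma_{ee'}(Q(e),Q(e'))$ is at most $K_i\tau$.
\item[(P4)] For every bond $C$ of $G$ and every palette $R$ of level at least $i$,
\[
g_i^{-2}\sum_{e\in C}\sum_{e'}\gamma_{ee'}(R\cap Q(e),Q(e'))\le K_i(\lambda|R|+\tau)\frac{|C|}{\Delta}.
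\]
\end{itemize}

At the last level, (P3) will exclude all conflicts. To maintain it, we must bias the random choices of edges with large load. Property (P4) ensures that these edges form a small part of every cut, so the bias does not prevent us from keeping the subgraphs regular.

\begin{lem}\label{step}
If $i<97$ and there is an $i$-good assignment, then there is an $(i+1)$-good assignment.
\end{lem}

\begin{proof}
Fix an $i$-good assignment, and write $g=g_{i+1}=g_i/s$ and $M=K_i\tau$. We identify a palette $\{u+1,\dots,v\}$ with the real interval $(u,v]$.

Give every edge $e$ an independent uniformly random \textit{label} $\theta_e$ in the real interval $Q(e)$. Let $L(e)$ be the union of those children $(u',v']$ of $Q(e)$ for which $\theta_e\in(u'-g/4,\,v'+g/4]$. The new palette of $e$ will be one of these children. There are at most two of them, so $L(e)$ has at most $3g$ colors. Each color of $Q(e)$ lies in $L(e)$ with probability at most $2/s$.

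Put $\omega_{ee'}=g^{-2}\gamma_{ee'}(L(e),L(e'))$. Then $\omega_{ee'}=\omega_{e'e}$, and
\begin{equation}\label{omega}
\sum_{e'}\omega_{ee'}\le s^2f(e)\quad\text{always},\qquad \sum_{e'}\EE\,\omega_{ee'}\le 4f(e)\le 4M .
\end{equation}

Call the label $\theta_e$ \textit{bad} if $\sum_{e'}\EE[\omega_{ee'}\mid\theta_e]>100M$. Call a pair $\{e,e'\}$ \textit{bad} if $\omega_{ee'}>100M$. By \eqref{omega} and Markov's inequality, the probabilities of the events of these two kinds that involve a given edge add up to at most $0.08$. Each event depends on at most two labels, so Lemma \ref{lll} applies with $a=1/4$. Let $\PP^*$ and $\EE^*$ refer to the distribution conditioned on there being no bad label and no bad pair. For every function $\varphi\ge0$ of $j$ labels, we have
\begin{equation}\label{spread}
\EE^*\varphi\le 2^j\,\EE\varphi .
\end{equation}
Each event that we have excluded concerns a single star. Hence the label vectors of different stars remain independent under $\PP^*$.

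Call $e$ \textit{light} if $f(e)\le M/s^2$, and \textit{heavy} otherwise. By \eqref{omega}, a light edge never has a bad label and is never in a bad pair. So the labels of the light edges remain independent and uniform under $\PP^*$.

We now define four types of events and bound their probabilities under $\PP^*$.

\medskip

\textsc{Type I} (cuts). Let $C=\delta(U)$ be a bond, let $Q=(u,v]$ be a palette of level $i$, and put $N=|C\cap H_Q|$. Apply (P4) with $R=Q$, and then use $\lambda/\tau\le s^{-5}$, $g_i\ge s^4$, and (P1). This shows that the number of heavy edges in $C\cap H_Q$ is at most
\[
s^2\Big(\frac{\lambda|Q|}{\tau}+1\Big)\frac{|C|}{\Delta}\le\frac{2g_i|C|}{s^2\Delta}\le\frac{2\cdot10^iN}{s^2}\le\frac{N}{100s}.
\]

Let $x$ be the common endpoint of two consecutive children of $Q$. Define $\xi_U$ as in Lemma \ref{flow}, with
\[
H=H_Q,\qquad p=\frac{x-u}{|Q|},\qquad F^\pm=F_x^\pm=\{e\in H_Q:\theta_e\le x\pm g/4\}.
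\]
The first kind of Type I event is that $\sum_{e\in C\cap H_Q}\xi_U(e)>0$. For a light edge, $\xi_U(e)$ has mean $-g/(4|Q|)\le-1/(5s)$. The heavy edges contribute at most $N/(100s)$ to the sum.

The second kind is that, for a given child $(u',v']$ of $Q$, fewer than $N/(10s)$ edges of $C\cap H_Q$ have their label in $(u'+g/4,\,v'-g/4]$. A light edge has its label there with probability at least $1/(3s)$.

In either event, a sum over the light edges deviates from its mean by at least $N/(10s)$ in a specified direction. This sum has at most $N$ independent terms, each confined to an interval of length $1$. By Hoeffding's inequality, (P1), and $g_i\ge s^4$, each event has probability at most
\[
\exp\big(-N/(50s^2)\big)\le\exp(-\Lambda^2|C|/\Delta).
\]

\medskip

\textsc{Type II} (tests). For a test $T$, put $z_e=|T_e\cap L(e)|/(3g)\in[0,1]$ and $\mu=K_i(|T|/\Delta+1)\ge1$. By (P2), $\sum_e\EE z_e\le\mu$. Use $2^z\le1+z$ on $[0,1]$, expand the product, and apply \eqref{spread} to each term. This gives
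\[
\EE^*\,2^{\sum_e z_e}\le\EE^*\prod_e(1+z_e)\le\prod_e(1+2\EE z_e)\le\exp(2\mu).
\]
The Type II event is that $\sum_ez_e>\mu\Lambda^3$. By Markov's inequality, its probability is at most $\exp(-\Lambda^2)$.

\medskip

\textsc{Type III} (loads). Fix an edge $e$. Put $z_{e'}=\omega_{ee'}/(100M)$ if $\{e,e'\}$ is not bad, and $z_{e'}=0$ otherwise. Let $\chi$ be the indicator that $\theta_e$ is not bad, so $\chi=1$ under $\PP^*$. Under the original distribution, the $z_{e'}$ are independent given $\theta_e$. Expanding as before, we get
\[
\EE^*\,2^{\sum_{e'}z_{e'}}\le\EE^*\Big[\chi\prod_{e'}(1+z_{e'})\Big]\le2\,\EE\Big[\chi\prod_{e'}\big(1+2\EE[z_{e'}\mid\theta_e]\big)\Big]\le2\exp(2).
\]
The Type III event is that $\sum_{e'}\omega_{ee'}>200M\Lambda^2$. Its probability is at most $2\exp(2)\,2^{-2\Lambda^2}\le\exp(-\Lambda^2)$.

\medskip

\textsc{Type IV} (loads on cuts). Let $C$ be a bond and $R$ a palette of level at least $i+1$. For ordered pairs $(e,e')$ with $e\in C$, put
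\[
y_{ee'}=\frac{\gamma_{ee'}(R\cap L(e),L(e'))}{100Mg^2}\le\frac{\omega_{ee'}}{100M},
\]
and let $Z$ be the sum of these weights. Put $\nu=(\lambda|R|/\tau+1)|C|/\Delta$ and $q=\lceil\nu\Lambda^2\rceil$. By (P4), $\EE Z\le\nu$. Since $\nu\ge1/4$, we have $q\le2\nu\Lambda^2$. The Type IV event is that $Z\ge16\Lambda^2q$, while no Type III event occurs for any edge in a star that meets $C$.

To bound its probability we count disjoint pairs, as Erd\H os and Tetali \cite{ET} do. Let $W$ be the sum of $y_{e_1e_1'}\cdots y_{e_qe_q'}$ over all sequences of $q$ ordered pairs that involve $2q$ distinct edges. On our event, the pairs that meet any given pair of positive weight have total weight at most $8\Lambda^2$. Choosing the pairs one at a time, we get
\[
W\ge(Z-8\Lambda^2q)^q\ge(8\Lambda^2q)^q .
\]
On the other hand, disjoint pairs are independent under the original distribution, so \eqref{spread} gives $\EE^*W\le4^q(\EE Z)^q\le(4\nu)^q$. Hence the event has probability at most
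\[
\Big(\frac{\nu}{2\Lambda^2q}\Big)^q\le\exp(-q)\le\exp(-\Lambda^2|C|/\Delta).
\]

\medskip

Now apply Lemma \ref{lll} under $\PP^*$, with the label vectors of the stars as variables and with $a=\Delta^{-7}$. An event of Type II or III depends on at most $\Delta^6$ stars, and a star is involved in at most $\Delta^7+\Delta$ such events. A bond $C$ gives at most $4\Delta$ events of Types I and IV, and each depends only on the at most $|C|$ stars that meet $C$. By Lemma \ref{bonds}, the sum in Lemma \ref{lll} is therefore at most
\[
4\Delta^7\exp(-\Lambda^2)+4\Delta^2\sum_{r\ge\Delta/4}\exp\Big(\frac{(c_0\Lambda-\Lambda^2)r}{\Delta}+2ar\Big)=\exp(-\Omega(\Lambda^2))\le a .
\]
So we may fix labels for which no event of any of the four types occurs.

Consider a palette $Q=(u,v]$ of level $i$. For each common endpoint $x$ of two consecutive children, Lemma \ref{flow} gives an $(x-u)$-regular spanning subgraph $F_x$ with $F_x^-\subseteq F_x\subseteq F_x^+$. Put $F_u=\emptyset$ and $F_v=H_Q$. Consecutive endpoints are more than $g/2$ apart, so these graphs are nested. To a child $Q'=(u',v']$ we assign the edges of
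\[
H_{Q'}=F_{v'}\setminus F_{u'} .
\]
This graph is $|Q'|$-regular. It contains every edge of $H_Q$ with label in $(u'+g/4,\,v'-g/4]$. As no Type I event of the second kind occurs, (P1) holds at level $i+1$.

Every $e\in H_{Q'}$ satisfies $Q'\subseteq L(e)$. Hence the quantities in (P2), (P3), and (P4) at level $i+1$ are at most, respectively,
\[
3\Lambda^3K_i\Big(\frac{|T|}{\Delta}+1\Big),\qquad 200\Lambda^2K_i\tau,\qquad 100MZ\le3200\Lambda^4K_i(\lambda|R|+\tau)\frac{|C|}{\Delta}.
\]
Since $K_{i+1}=\Lambda^5K_i$, the new assignment is $(i+1)$-good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{konig}]
Assign $[\Delta]$ to every edge. Properties (P1) and (P2) are clear. Properties (P3) and (P4) hold because $\sum_{e'}\gamma_{ee'}(R,[\Delta])\le|R|\Delta^{3/4}=\lambda|R|\Delta$ for every $e$ and $R$. So this assignment is $0$-good, and Lemma \ref{step} yields a $97$-good assignment.

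For the latter, (P3) gives
\[
\sum_{e'}\gamma_{ee'}(Q(e),Q(e'))\le K_{97}\,\tau\,g_{97}^2<1
\]
for every $e$. Thus there is no conflict between colors taken from the assigned palettes. By K\H onig's theorem, each $H_Q$ has a proper edge coloring with the colors of $Q$. Together these colorings form a proper edge coloring of $G$ that satisfies (1). Statement (2) follows from (P2), as $g_{97}K_{97}\le\Delta^{1/25}$.
\end{proof}

\section{Orthogonal chain decompositions}

We now deduce Theorem \ref{main}. Let $n$ be sufficiently large, and put
\[
m=\lfloor n/2\rfloor,\qquad k=m+1,\qquad t=\lceil n^{0.55}\rceil .
\]

\subsection{Layer graphs and long jumps}

Let $m+1\le\Delta\le m+t+1$. Let $G_0$ be the inclusion graph between layer $\Delta$, whose members we call \textit{new}, and layer $\Delta-1$, whose members we call \textit{old}. New vertices have degree $\Delta$, and old vertices have degree $n-\Delta+1\le\Delta$. A \textit{twin} of a new vertex is an additional new vertex with the same neighbors. Let $G_1$ be obtained from $G_0$ by adding some twins, possibly none.

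Suppose that all old vertices have degree less than $\Delta$ in $G_1$. The \textit{double} of $G_1$ consists of two disjoint copies of $G_1$, together with $\Delta-\deg_{G_1}(Y)$ parallel \textit{vertical} edges between the two copies of each old vertex $Y$. It is $\Delta$-regular and bipartite. We let $V_1$ be the part that contains the new vertices of the first copy.

\begin{lem}\label{layer}
The double of $G_1$ is well-knit. If $n=2\Delta-1$, then $G_0$ itself is well-knit.
\end{lem}

\begin{proof}
The graphs are clearly connected. We first prove (K1) for $G_0$. A cycle of $G_0$ corresponds to a closed walk in the Johnson graph on the old sets, in which each move exchanges one element for another. It suffices to reduce this walk to a trivial one using closed walks with three or four moves, as these correspond to closed walks of length at most $8$ in $G_0$.

Consider a move from $Y$ that replaces $a$ by $b$, and suppose that some integer $c$ lies strictly between $a$ and $b$. If $c\notin Y$, we can instead replace $a$ by $c$ and then $c$ by $b$. If $c\in Y$, we can replace $c$ by $b$ and then $a$ by $c$. So, using triangles, we may assume that every move changes one element by $1$.

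Now take a set $Y$ on the walk with the largest sum of elements. Its two neighbors on the walk arise by lowering elements $a$ and $b$ of $Y$ by $1$. If $a=b$, we delete these two moves. Otherwise we use a square to replace $Y$ by the set in which both $a$ and $b$ are lowered. In both cases the total of the element sums along the walk decreases. So the process ends, which proves (K1) for $G_0$.

In the double, a passage through a twin can be rerouted through the original vertex by adding a $4$-cycle. Parallel vertical edges form $2$-cycles. Vertical edges at two old sets that differ by one exchange lie on a common $6$-cycle with no twin and no other vertical edge. By adding such cycles, we can turn any element of the cycle space into one that uses no twin and at most one vertical edge. The number of vertical edges used is even, so it is zero. What remains lies in the two copies of $G_0$, and (K1) follows.

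For (K2), consider an edge between an old set $Y$ and a new set $X$. For $a\in Y$ and $c\notin X$, take the path
\[
X,\quad X-a,\quad X-a+c,\quad Y-a+c,\quad Y+c,\quad Y .
\]
Using each $a$ and each $c$ at most once gives $\min\{\Delta-1,n-\Delta\}\ge\Delta/4$ internally disjoint paths. The same paths work with a twin in place of $X$. For a vertical edge at $Y$, fix $a\in Y$. For each $c\notin Y$, follow $Y,\,Y+c,\,Y+c-a$ in the first copy, cross a vertical edge, and return along the same sets in the second copy. These paths are also internally disjoint.
\end{proof}

Let $\cO^+$ be the family of sets of size more than $m+t$, and $\cO^-$ the family of sets of size less than $m-t$. The next lemma provides their long jumps.

\begin{lem}\label{outer}
There is an injection $\phi$ from $\cO^+$ to layer $m+2$ such that $\phi(X)\subset X$ for all $X$, and every set of layer $m+1$ is contained in at most one image. Likewise, there is an injection $\phi$ from $\cO^-$ to layer $m-2$ such that $\phi(X)\supset X$ for all $X$, and every set of layer $m-1$ contains at most one image.
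\end{lem}

\begin{proof}
By Chernoff's inequality, $|\cO^+|\le2^n\exp(-n^{0.1})$. Let each $X\in\cO^+$ spread a weight of $n^3$ evenly over its subsets in layer $m+2$. By symmetry, every set of that layer receives weight $n^3|\cO^+|/\binom{n}{m+2}\le1$. So the members of any $\cA\subseteq\cO^+$ together have at least $n^3|\cA|$ subsets in the layer. By Hall's theorem, we can give each $X$ a list of $n^3$ of its subsets in layer $m+2$, with all lists disjoint.

The Johnson graph on layer $m+2$ has maximum degree at most $n^2$. Haxell's theorem \cite{H} states that in a graph of maximum degree $d$, disjoint vertex sets of size at least $2d$ have an independent transversal. An independent transversal of our lists defines $\phi$. The proof for $\cO^-$ is the same with inclusions reversed.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
Replace each $X\in\cO^+\cup\cO^-$ by a twin of $\phi(X)$. A twin is a separate object, although we use the set $\phi(X)$ when we speak of its elements or its layer.

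For each $\alpha\in[k]$ we build a system of chains, called \textit{$\alpha$-chains}. At the start, each set of layer $m$ is an $\alpha$-chain by itself. For $j=1,\dots,t$, we perform \textit{upper step $j$}, which adds layer $m+j$, and then \textit{lower step $j$}, which adds layer $m-j$. The twins are added along with their layers, in the two steps with $j=2$. A chain is never extended beyond a twin. We write $\cC_\alpha(Y)$ for the current $\alpha$-chain through $Y$.

We describe the upper steps. The lower steps are defined in the same way after taking complements.

\medskip

\textsc{The graph.} In upper step $j$, put $\Delta=m+j$. Let $G_1$ be the inclusion graph between layers $m+j-1$ and $m+j$, with the twins added as new vertices if $j=2$. In lower step $j$, the corresponding value is $\Delta=n-m+j$. In both cases $\Delta\ge k$.

If $n$ is odd and we are in upper step $1$, then $G_1=G_0$ is regular. In this case we let $G=G_1$, with the new vertices forming $V_1$. In every other step, $2\Delta-n-1\ge1$. For $j=2$ we even have $2\Delta-n-1\ge2$, and by Lemma \ref{outer} the twins raise the degree of an old vertex by at most one. So all old vertices have degree less than $\Delta$. We then let $G$ be the double of $G_1$, and identify $G_1$ with its first copy. In all cases $G$ is well-knit by Lemma \ref{layer}.

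\medskip

\textsc{The conflicts.} Let $X$ be a new vertex of $G_1$ with distinct neighbors $Y,Y'$, and let $\alpha,\beta\in[k]$ be distinct. We join $(XY,\alpha)$ and $(XY',\beta)$ in $\Gamma$ if
\[
\cC_\alpha(Y)\cap\cC_\beta(Y')\ne\emptyset .
\]
There are no other conflicts. We apply Theorem \ref{konig} to $G$, $\Gamma$, and the tests defined below. Every new vertex $X$ of $G_1$ is then on exactly one edge $XY$ of each color $\alpha\in[k]$, and we append $X$ to $\cC_\alpha(Y)$. As the coloring is proper, each chain receives at most one new member.

Thus every chain runs through consecutive layers and contains exactly one set of layer $m$. Two consecutive members of an $\alpha$-chain are joined by an edge of color $\alpha$, and each edge is colored in only one step. In particular, two consecutive members determine $\alpha$.

\medskip

\textsc{The tests.} For $4\le j\le t$, we prepare for upper step $j$ by imposing tests in upper step $j-1$. No other upper step has tests.

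For $X$ in layer $m+j$ and $D\subseteq X$, let $T(X,D)$ consist of all pairs $(e,\beta)$ with $\beta\in[k]$ for which there are distinct $b,b',b''\in D$ such that
\begin{itemize}
\item $e$ is the edge between $X-b$ and $X-b-b'$, and
\item the edge between $X-b-b'$ and $X-b-b'-b''$ received color $\beta$ in upper step $j-2$.
\end{itemize}
Clearly $|T(X,D)|\le|D|^3$.

We use the tests $T(X,D)$ with $D=(X\setminus B)\cup\{x\}$. Here $x\in X$, and $B$ is the smallest member, just before upper step $j-1$, of a chain $\cC_\alpha(W)$ with $\alpha\in[k]$ and $W\subset X$ in layer $m+j-2$. All these sets $D$ have size at most $2t$, and each $X$ gives at most $n^4$ of them. A given edge occurs in tests for at most $n$ sets $X$. Hence each test has size at most $8t^3\le\Delta^6$, and each edge occurs in at most $n^5\le\Delta^6$ tests, as required.

\medskip

\textsc{The degrees of $\Gamma$.} Assume that all earlier steps have been carried out, and fix $(XY,\alpha)$ in upper step $j$. Let $D$ be the set of elements of $X$ missing from the smallest member of $\cC_\alpha(Y)$. Then $|D|\le2j$, and the same bound holds in lower step $j$.

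Suppose that $(XY',\beta)$ is in conflict with $(XY,\alpha)$, and let $Z$ be a common member of the two chains. Then $X\setminus Z\subseteq D$. Also $Z\ne Y'$, because the only member of $\cC_\alpha(Y)$ in the layer of $Y'$ is $Y$. So the two largest members of $\cC_\beta(Y')$ are $Y'=X-b$ and $X-b-b'$, for some $b,b'\in D$. These two members determine $Y'$ and $\beta$. If $j\le3$, it follows that $(XY,\alpha)$ has degree at most $|D|^2\le36$.

Now let $j\ge4$. If $Z=X-b-b'$, then $Z$ is the second largest member of $\cC_\alpha(Y)$, and $Y'$ is the unique set other than $Y$ strictly between $Z$ and $X$. This accounts for at most one conflict. In every other conflict, the third largest member of $\cC_\beta(Y')$ contains $Z$, so it equals $X-b-b'-b''$ for some $b''\in D$. Then the edge $e$ between $X-b$ and $X-b-b'$ received color $\beta$ in upper step $j-1$, and $(e,\beta)\in T(X,D)$. Different conflicts give different edges $e$.

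The set $T(X,D)$ was one of the tests of that step. Indeed, in upper step $j-1$ the set $Y$ was appended to a chain $\cC_\alpha(W)$ with $W\subset Y$. Since then, only lower step $j-1$ has taken place, and it changed the smallest member of this chain by at most one element. By Theorem \ref{konig} (2), the degree of $(XY,\alpha)$ is at most
\[
1+n^{1/25}\big(8t^3/m+1\big)=O(n^{0.69}),
\]
which is less than $\Delta^{3/4}$.

The same argument applies to the lower steps, since exactly one upper step takes place between lower steps $j-1$ and $j$. Hence all $2t$ steps can be carried out.

\medskip

\textsc{Orthogonality.} Suppose that at the end an $\alpha$-chain and a $\beta$-chain with $\alpha\ne\beta$ have two common members. A chain starts with one member and gains at most one in each step, so one of the two, say $X$, was added later than the other. In the step that added $X$, let $XY$ and $XY'$ be its edges of colors $\alpha$ and $\beta$. Then $Y\ne Y'$, and the other common member already lay in $\cC_\alpha(Y)\cap\cC_\beta(Y')$. So $(XY,\alpha)$ and $(XY',\beta)$ were in conflict, contrary to Theorem \ref{konig} (1).

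Finally, replace every twin by the set $X\in\cO^+\cup\cO^-$ that it represents. If $X\in\cO^+$, its twin is the top of each of its chains and $\phi(X)\subset X$. If $X\in\cO^-$, its twin is the bottom of each of its chains and $\phi(X)\supset X$. So chains remain chains, and the sizes of their intersections do not change. For each $\alpha\in[k]$, the $\alpha$-chains now partition $2^{[n]}$, and there are $\binom nm$ of them. We have obtained $k=\lfloor n/2\rfloor+1$ pairwise orthogonal chain decompositions.
\end{proof}

\begin{rem}
The value of $n_0$ given by the proof is very large, and we do not settle Conjecture \ref{conj} for $n<n_0$. Also, our chains need not be symmetric, and Conjecture \ref{conj} does not require them to be. The argument therefore does not determine the maximum number of almost orthogonal or edge-disjoint symmetric chain decompositions, which are studied in \cite{DJMS,GJMSW,Sp}.
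\end{rem}

\begin{thebibliography}{99}

\bibitem{BL} Y. Bilu and N. Linial, Lifts, discrepancy and nearly optimal spectral gap, \textit{Combinatorica} 26 (2006), 495--519.

\bibitem{DJMS} K. D\"aubel, S. J\"ager, T. M\"utze, and M. Scheucher, On orthogonal symmetric chain decompositions, \textit{Electron. J. Combin.} 26 (2019), P3.64.

\bibitem{DP} M. Delcourt and L. Postle, Finding an almost perfect matching in a hypergraph avoiding forbidden submatchings, arXiv:2204.08981.

\bibitem{ET} P. Erd\H os and P. Tetali, Representations of integers as the sum of $k$ terms, \textit{Random Structures Algorithms} 1 (1990), 245--261.

\bibitem{GJKKL} S. Glock, F. Joos, J. Kim, M. K\"uhn, and L. Lichev, Conflict-free hypergraph matchings, \textit{J. London Math. Soc.} 109 (2024), e12899.

\bibitem{GJMSW} P. Gregor, S. J\"ager, T. M\"utze, J. Sawada, and K. Wille, Gray codes and symmetric chains, \textit{J. Combin. Theory Ser. B} 153 (2022), 31--60.

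\bibitem{HSS} B. Haeupler, B. Saha, and A. Srinivasan, New constructive aspects of the Lov\'asz local lemma, \textit{J. ACM} 58 (2011), Article 28.

\bibitem{H} P. E. Haxell, A note on vertex list colouring, \textit{Combin. Probab. Comput.} 10 (2001), 345--347.

\bibitem{JP} V. Jain and H. T. Pham, Optimal thresholds for Latin squares, Steiner triple systems, and edge colorings, \textit{Proceedings of the ACM--SIAM Symposium on Discrete Algorithms}, 2024.

\bibitem{Ka} D. R. Karger, Minimum cuts in near-linear time, \textit{J. ACM} 47 (2000), 46--76.

\bibitem{Ke} P. Keevash, The optimal edge-colouring threshold, arXiv:2212.04397.

\bibitem{LPW} B. Li, B. Patk\'os, and C. Wang, Maximal anti-Ramsey problems for posets, arXiv preprint, August 2026.

\bibitem{Sch} A. Schrijver, \textit{Combinatorial Optimization: Polyhedra and Efficiency}, Springer, 2003.

\bibitem{SK} J. Shearer and D. J. Kleitman, Probabilities of independent choices being ordered, \textit{Stud. Appl. Math.} 60 (1979), 271--276.

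\bibitem{Sp} H. Spink, Orthogonal symmetric chain decompositions of hypercubes, \textit{SIAM J. Discrete Math.} 33 (2019), 910--932.

\bibitem{Ti} \'A. Tim\'ar, Cutsets in infinite graphs, \textit{Combin. Probab. Comput.} 16 (2007), 159--166.

\end{thebibliography}

\end{document}
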